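# Strong unique continuation on Carnot groups: true in step two, false from step four on

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garofalo and Rotz asked whether every sub-Laplacian on a Carnot group has the strong unique continuation property, and whether the Almgren frequency of a harmonic function is always locally bounded. We prove that both statements hold on every group of step two, with no analytic hypoellipticity and no extra hypothesis on the solution. We prove that both fail on an explicit group of each step $r\ge4$. We also show that, already in step two, the order of vanishing can be exponentially larger than in the elliptic theory.

## 1. Introduction

Let $G$ be a Carnot group with identity $e$, dilations $\delta_r$ and homogeneous dimension $Q$. A *sub-Laplacian* is an operator $\mathcal L=\sum_{j=1}^nX_j^2$, where the left-invariant fields $X_j$ form a basis of the first layer. Solutions of $\mathcal Lu=0$ are called *harmonic*. They are smooth [15], but in general not real analytic, even on the product $\mathbb H^1\times\mathbb R$ of the Heisenberg group with a line [6].

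A smooth function is *flat* at a point if it vanishes there together with all its derivatives. Equivalently, its $L^2$ norm on the ball of radius $r$ about the point is $O(r^k)$ for every $k$. The operator $\mathcal L$ has the *strong unique continuation property* (SUCP) if a harmonic function on a connected open set that is flat at one point vanishes identically.

### Previous results

For the Baouendi–Grushin operators $\Delta_z+|z|^{2\beta}\Delta_t$, Garofalo [9] proved the SUCP by means of a monotone frequency function. This was extended to variable coefficients by Garofalo and Vassilev [13]. Banerjee and Garofalo obtained bounds for the order of vanishing [4], and recently treated bounded and singular potentials [5].

These operators serve as models for sub-Laplacians, about which much less is known.

* By Bony's theorem [7], a harmonic function on a connected open set that vanishes on a nonempty *open* subset is zero. Bahouri [2] showed that even this can fail once a smooth potential is added.
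* Among groups of step two, $\mathcal L$ is analytic hypoelliptic exactly on the Métivier groups [18], which include those of Heisenberg type. There the SUCP follows from analyticity, and the frequency is locally bounded [12]. This class excludes all nontrivial direct products, all groups with first layer of odd dimension, and all free groups with at least three generators.
* On general groups, the SUCP and bounds for the order of vanishing are known for solutions that satisfy an additional differential inequality on their "discrepancy" [11, 12, 3, 1].

Garofalo and Rotz [12] singled out as fundamental the question of whether every sub-Laplacian has the SUCP, together with the conjecture that the frequency of a harmonic function is locally bounded. The problem is restated as open in [10].

To recall the frequency, let $\Gamma$ be the fundamental solution of $-\mathcal L$, and put $d=\Gamma^{-1/(Q-2)}$ and $u_g=u(g\,\cdot)$. For real $u$,

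$$
N_g(u,r)=\frac{r}{\mathcal H(r)}\int_{\{d<r\}}\sum_j(X_ju_g)^2,
\qquad
\mathcal H(r)=\int_{\{d=r\}}u_g^2\,\frac{\sum_j(X_jd)^2}{|\nabla d|}\,dS .
$$

### New results

**Theorem A.** *Let $\mathcal L$ be any sub-Laplacian on any Carnot group $G$ of step two, and let $\Omega\subset G$ be open and connected. Let $u\in C^\infty(\Omega\times(-T,0])$ solve $\partial_su=\mathcal Lu$. If $u(\cdot,0)$ is flat at a point of $\Omega$, then $u(\cdot,0)\equiv0$ in $\Omega$.*

*In particular, $\mathcal L-\nu$ has the SUCP for every $\nu\in\mathbb C$.*

The last assertion follows by applying the first to $e^{\nu s}u(g)$.

**Theorem B.** *There is a real function $u\in C^\infty(\mathbb R^4)$ that solves*

$$
\partial_x^2u+\partial_y^2u+(x^3\partial_t-y\,\partial_z)^2u=0, \tag{1}
$$

*is flat at every point of $\{x=t=0,\ z\ge0\}$, and does not vanish identically on any nonempty open set.*

*Consequently, for every $r\ge4$ there is a Carnot group of step $r$ and dimension $r+3$ with a nonzero entire harmonic function that is flat at $e$. Its frequency at $e$ is unbounded as the radius tends to $0$. The same holds for every sub-Laplacian on every free Carnot group with at least three generators and step at least four.*

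Thus Bony's theorem for Hörmander operators with analytic coefficients cannot be strengthened to strong unique continuation. Theorems A and B decide whether all groups of step $r$ have the SUCP for every $r$ except $r=3$. **We do not settle step three.**

On a group of step two we use exponential coordinates $g=(x,t)$, with $x$ in the first layer and $t$ in the second. We put $\rho(g)^2=|x|^2+|t|$ and $B_r=\{\rho<r\}$. The *order* of $u$ at $g$ is the lowest homogeneous degree in the Taylor series of $u_g$ at $e$, where $x$ has degree one and $t$ has degree two.

**Corollary C.** *Let $G$ have step two, and let $\Omega\subset G$ be open and connected.*

1. *If $u\not\equiv0$ is real and harmonic in $\Omega$, then for every $g\in\Omega$ the frequency $N_g(u,r)$ converges as $r\to0$ to the order of $u$ at $g$, which is finite.*
2. *The zero set of such a function lies in a countable union of smooth hypersurfaces. In particular it has measure zero.*
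3. *For every $M\ge1$ there is $k_G(M)<\infty$ with the following property. If $u\not\equiv0$ is harmonic in $B_2$ and $\sup_{B_2}|u|\le M\sup_{B_1}|u|$, then $u$ has order at most $k_G(M)$ at every point of $\overline{B_1}$.*
4. *Suppose $f\in C^\infty(\Omega)$ satisfies $\sup_K|\mathcal L^kf|\le C_K^{k+1}(2k)!$ for every compact $K\subset\Omega$ and all $k\geq 0$. If $f$ is flat at a point, then $f\equiv0$.*

For the Laplacian, and for the operators in [4], the bound corresponding to part 3 is $O(1+\log M)$. This is the dependence that monotonicity of a frequency gives. It is false in step two.

**Theorem D.** *On $G=\mathbb H^1\times\mathbb R$, any bound as in Corollary C(3) satisfies $k_G(M)\ge cM^{1/9}$ for large $M$, with $c>0$.*

### Method

To prove Theorem A we average the solution, against a polynomial, over a horizontal Euclidean ball of radius $\sqrt\tau$. Although the solution need not be analytic, these averages extend holomorphically to a half-disc $\{\operatorname{Re}\tau>0,\ |\tau|<\tau_0\}$, with Gevrey bounds of order two. The opening $\pi$ is exactly the critical one in Watson's classical uniqueness theorem for asymptotic series. The extension comes from an algebraic cancellation, identity (8) below, in the heat kernel formula of Hulanicki, Gaveau and Cygan [16, 14, 8].

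Theorem B is proved by superposing exponential solutions, a device used in [6] to construct non-analytic solutions. Our exponentials grow *subexponentially* in their parameter. They can therefore be integrated against a function all of whose moments vanish, as in Stieltjes' examples for the moment problem. This proof, in Section 6, is independent of Sections 2–4.

## 2. The heat kernel in step two

We write $G=\mathbb R^n\times\mathbb R^m$ with

$$
(x,t)(x',t')=\big(x+x',\ t+t'+\tfrac12[x,x']\big),
$$

in such a way that the $X_j$ correspond to the standard basis of $\mathbb R^n$. Then $Q=n+2m$. Throughout, $\langle\cdot,\cdot\rangle$ is the complex **bilinear** extension of the Euclidean product, and $\|\cdot\|$ is the operator norm on $\mathbb C^n$.

Define skew-symmetric matrices $J_\lambda$, linear in $\lambda\in\mathbb C^m$, by $\langle J_\lambda x,x'\rangle=\langle\lambda,[x,x']\rangle$. The brackets span $\mathbb R^m$, so $\lambda\mapsto J_\lambda$ is injective. Set

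$$
H=iJ_\lambda,\qquad A(\lambda)=H\coth H,\qquad S(\lambda)=\frac{H}{\sinh H},\qquad D(\lambda)=(\det S(\lambda))^{1/2}.
$$

For real $\lambda=\xi$ the matrix $H$ is Hermitian. The matrices $A(\xi)$ and $S(\xi)$ are then real symmetric, and

$$
\mathrm{Id}\le A(\xi)\le(1+\|J_\xi\|)\,\mathrm{Id},\qquad 0<S(\xi)\le\mathrm{Id}. \tag{2}
$$

By [16, 14, 8], the heat semigroup is $e^{\sigma\mathcal L}f(g')=\int_Gf(g)h_\sigma(g^{-1}g')\,dg$. Here $h_\sigma=\sigma^{-Q/2}h\circ\delta_{1/\sqrt\sigma}$ is a probability density, and

$$
h(x,t)=c_{n,m}\int_{\mathbb R^m}e^{i\langle\lambda,t\rangle}D(\lambda)\,e^{-\frac14\langle A(\lambda)x,x\rangle}\,d\lambda,
\qquad c_{n,m}=(4\pi)^{-n/2}(2\pi)^{-m}. \tag{3}
$$

**Lemma 1.** *There are $\eta_0,c_0,C>0$ such that $A$, $S$ and $D$ extend holomorphically to a neighbourhood of the tube*

$$
\mathcal T=\{\lambda=\xi+i\eta:\ \xi,\eta\in\mathbb R^m,\ |\eta|\le\eta_0\},
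$$

*and on $\mathcal T$*

$$
\|A(\lambda)-A(\xi)\|\le\tfrac12,\qquad \|S(\lambda)\|\le2,\qquad |D(\lambda)|\le Ce^{-c_0|\xi|}. \tag{4}
$$

*The matrices $H,A,S$ commute, and*

$$
H^T=-H,\qquad A^T=A,\qquad S^T=S,\qquad A^2-H^2=S^2. \tag{5}
$$

*Proof.* Write $H=H_0+E$, where $H_0=iJ_\xi$ is Hermitian and $E=-J_\eta$. We work in the convex open tube where $\|E\|<\frac12$.

Let $\mathcal U$ be the union of the open unit discs centred at the eigenvalues of $H_0$. It lies in the strip $\Sigma=\{|\operatorname{Im}z|\le1\}$, and its boundary has length at most $2\pi n$. For $z\notin\mathcal U$ we have $\|(z-H_0)^{-1}\|\le1$, hence $\|(z-H)^{-1}\|\le2$. So the spectrum of $H$ lies in $\mathcal U$, and Cauchy's formula on $\partial\mathcal U$ gives

$$
\|\varphi(H)\|\le2n\sup_\Sigma|\varphi|
$$

for every $\varphi$ holomorphic near $\Sigma$.

Let $f(z)$ be $z\coth z$ or $z/\sinh z$. Both are holomorphic near $\Sigma$ with bounded derivative on $\Sigma$. In particular $f(H)$ is holomorphic in $\lambda$. Let $v$ be a unit eigenvector of $H_0$ with eigenvalue $\mu$, and put $\varphi(z)=(f(z)-f(\mu))/(z-\mu)$. Then $\sup_\Sigma|\varphi|\le\sup_\Sigma|f'|$, and

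$$
(f(H)-f(H_0))v=\varphi(H)(H-\mu)v=\varphi(H)Ev .
$$

Using an orthonormal basis of such vectors we obtain

$$
\|f(H)-f(H_0)\|\le2n^{3/2}\sup_\Sigma|f'|\,\|E\|.
$$

For small $\eta_0$, this and (2) give the first two bounds in (4).

The function $z/\sinh z$ has no zeros in $\Sigma$. Hence $\det S$ has a holomorphic square root on the tube that is positive on $\mathbb R^m$. The eigenvalues $\mu_j$ of $H$ satisfy

$$
\operatorname{Re}\sum_j\mu_j^2=\operatorname{Re}\operatorname{tr}H^2=\|J_\xi\|_{HS}^2-\|J_\eta\|_{HS}^2 .
$$

By injectivity of $\xi\mapsto J_\xi$, it follows that $\max_j|\mu_j|\ge c'|\xi|-C$ with $c'>0$. Since $|z/\sinh z|\le Ce^{-|z|/2}$ on $\Sigma$, the bound for $D$ follows.

Finally, (5) holds because $H$ is skew-symmetric, both functions $f$ are even, and $z^2\coth^2z-z^2=z^2/\sinh^2z$. ∎

## 3. Horizontal means at complex radius

Let $P$ be a homogeneous polynomial of degree $\ell$ on $\mathbb R^n$. For $\tau>0$ define

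$$
\mathcal M_Pv(g,\tau)=\int_{|\theta|<1}v\big(g\cdot(\sqrt\tau\,\theta,0)\big)\,P(\sqrt\tau\,\theta)\,(1-|\theta|^2)\,d\theta .
$$

The following estimate is the core of the proof.

**Proposition 2.** *There are $\varepsilon,c\in(0,1)$, independent of $P$, such that $\mathcal M_Ph$ extends to a continuous function $K_P$ on $G\times\{\operatorname{Re}\tau>-\varepsilon\}$, holomorphic in $\tau$, with*

$$
|K_P(g,\tau)|\le C_P\,e^{5|\tau|-c\rho(g)^2}.
$$

*Proof.* Let $g=(x,t)$. Since $g\cdot(y,0)=(x+y,\,t+\frac12[x,y])$, formula (3) gives, for $\tau>0$,

$$
\mathcal M_Ph(g,\tau)=c_{n,m}\int_{\mathbb R^m}e^{i\langle\lambda,t\rangle}D(\lambda)\,e^{-\frac14\langle Ax,x\rangle}\,\mathcal I(\tau,\lambda,x)\,d\lambda, \tag{6}
$$

where

$$
\mathcal I=\int_{|\theta|<1}e^{-\frac\tau4\langle A\theta,\theta\rangle+\sqrt\tau\langle b,\theta\rangle}P(\sqrt\tau\,\theta)(1-|\theta|^2)\,d\theta,
\qquad b=\tfrac12(H-A)x .
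$$

The substitution $\theta\mapsto-\theta$ shows that $\mathcal I$ is an even entire function of $\sqrt\tau$. It is therefore entire in $\tau$. It is also holomorphic in $\lambda$ near $\mathcal T$.

Choose $\varepsilon\in(0,1)$ so that $\varepsilon\|J_\xi\|\le\frac12c_0|\xi|$ for all real $\xi$. We estimate $\mathcal I$ for $\lambda=\xi+i\eta\in\mathcal T$ and $\operatorname{Re}\tau>-\varepsilon$.

*Step 1: reduction to Gaussian integrals.* Put

$$
p_0=1+\varepsilon\|A(\xi)\|+5|\tau|,\qquad W=p\,\mathrm{Id}+\tfrac\tau4A(\lambda)\quad\text{for }\operatorname{Re}p=p_0 .
$$

The matrix $W$ is complex symmetric, so its entrywise real part equals its Hermitian part. By (2) and (4),

$$
\operatorname{Re}(\tau A(\lambda))\ge-\big(\varepsilon\|A(\xi)\|+\tfrac12|\tau|\big)\mathrm{Id}.
$$

Hence $\operatorname{Re}W\ge(1+4|\tau|)\mathrm{Id}$, and so $|Wv|\ge(1+4|\tau|)|v|$ for all $v\in\mathbb C^n$. In particular,

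$$
|\det W|\ge1,\qquad\|\tau W^{-1}\|\le\tfrac14. \tag{7}
$$

Insert in $\mathcal I$ the Laplace inversion formula

$$
(1-|\theta|^2)_+=\frac1{2\pi i}\int_{\operatorname{Re}p=p_0}e^{p(1-|\theta|^2)}\frac{dp}{p^2}.
$$

The resulting integral over $p$ and $\theta\in\mathbb R^n$ converges absolutely. For any $b\in\mathbb C^n$,

$$
\int_{\mathbb R^n}e^{-\langle W\theta,\theta\rangle+\sqrt\tau\langle b,\theta\rangle}P(\sqrt\tau\,\theta)\,d\theta
=\frac{\pi^{n/2}}{(\det W)^{1/2}}\;P(\partial_b)\,e^{\frac\tau4\langle W^{-1}b,b\rangle}.
$$

Therefore

$$
\mathcal I=\frac{\pi^{n/2}}{2\pi i}\int_{\operatorname{Re}p=p_0}\frac{\Pi_P(\tau W^{-1},b)}{(\det W)^{1/2}}\;e^{p+\frac\tau4\langle W^{-1}b,b\rangle}\,\frac{dp}{p^2}.
$$

Here $\Pi_P$ is a polynomial in the entries of its arguments. It depends only on $P$ and has degree at most $\ell$ in $b$. By (7), and since $|b|\le C(1+|\xi|)|x|$,

$$
|\Pi_P(\tau W^{-1},b)|\le C_P(1+|\xi|)^\ell(1+|x|)^\ell .
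$$

*Step 2: the cancellation.* The vector $b$ can have length comparable to $|\xi||x|$, so a direct bound for $\langle W^{-1}b,b\rangle$ would not suffice. But $W$ commutes with $H$, $A$ and $S$, and (5) gives

$$
(H-A)^T(H-A)=-(H+A)(H-A)=S^2 .
$$

Consequently

$$
\langle W^{-1}b,b\rangle=\tfrac14\langle W^{-1}Sx,Sx\rangle. \tag{8}
$$

By (4) and (7), this yields $\big|\frac\tau4\langle W^{-1}b,b\rangle\big|\le|x|^2/16$, uniformly in $\lambda$, $\tau$ and $p$. Also $\int|p|^{-2}|dp|=\pi/p_0\le\pi$, and $p_0\le2+\frac12c_0|\xi|+5|\tau|$. We conclude that

$$
|\mathcal I|\le C_P(1+|\xi|)^\ell(1+|x|)^\ell\exp\Big(\tfrac12c_0|\xi|+5|\tau|+\tfrac1{16}|x|^2\Big).
$$

*Step 3: integration in $\lambda$.* By (2) and (4), $\operatorname{Re}\langle A(\lambda)x,x\rangle\ge\frac12|x|^2$. So on $\mathcal T$ the integrand in (6) is bounded by

$$
C_P\exp\Big(-\langle\eta,t\rangle-\tfrac14c_0|\xi|+5|\tau|-\tfrac1{32}|x|^2\Big).
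$$

Taking $\eta=0$, we see that (6) defines the required continuous extension $K_P$, holomorphic in $\tau$. If $t\ne0$, the same bound and Cauchy's theorem allow us to move the contour to $\mathbb R^m+i\eta_0t/|t|$. The proposition follows with $c=\min(\eta_0,1/32)$. ∎

## 4. Proof of Theorem A

We need the following form of Watson's uniqueness theorem.

**Lemma 3.** *Let $F$ be holomorphic in $V=\{\operatorname{Re}\tau>0,\ |\tau|<\tau_0\}$, with all derivatives continuous on $\overline V$. Suppose that, for some $C,R>0$ and all $k\ge0$,*

$$
\sup_V|F^{(k)}|\le CR^k(k!)^2,\qquad F^{(k)}(0)=0 .
$$

*Then $F\equiv0$.*

*Proof.* Taylor's formula gives $|F(\tau)|\le C\,k!\,(R|\tau|)^k$ for every $k$. Divide by $k!\,(2R|\tau|)^k$ and sum over $k$ to get

$$
|F(\tau)|\le2Ce^{-1/(2R|\tau|)}.
$$

Thus $\Phi(\zeta)=F(1/\zeta)$ is holomorphic near the half-plane $\operatorname{Re}\zeta\ge2/\tau_0$, and there $|\Phi(\zeta)|\le2Ce^{-|\zeta|/(2R)}$. So $\Phi$ is bounded, and

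$$
\int_{\mathbb R}\frac{\log|\Phi(2/\tau_0+iy)|}{1+y^2}\,dy=-\infty .
$$

For a bounded holomorphic function in a half-plane that is not identically zero, this integral is finite [17, Chapter III]. Hence $\Phi\equiv0$, and so $F\equiv0$. ∎

From now on $\tau_0=c/10<1$, where $c$ is the constant of Proposition 2.

**Proposition 4.** *Let $u\in C^\infty(B_2\times[-1,0])$ solve $\partial_su=\mathcal Lu$, and put $u_0=u(\cdot,0)$. If $u_0$ is flat at $e$, then $u_0$ is flat at every point $(y,0)$ with $|y|^2<\tau_0$.*

*Proof.* Choose $\chi\in C_c^\infty(B_2\times(-1,0])$ equal to $1$ on $B_1\times[-\frac12,0]$. Let $f=(\partial_s-\mathcal L)(\chi u)$, which is bounded and compactly supported. If $f(g,-\sigma)\ne0$ with $0<\sigma\le1$, then $\rho(g)\ge1$ or $\sigma\ge\frac12$. In both cases

$$
\frac{\rho(g)^2}{\sigma}\ge\frac1\sigma-2. \tag{9}
$$

By Duhamel's formula,

$$
u_0(g')=\int_0^1\!\!\int_Gf(g,-\sigma)\,h_\sigma(g^{-1}g')\,dg\,d\sigma\qquad(g'\in B_1).
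$$

Fix a homogeneous polynomial $P$ of degree $\ell$. By Fubini's theorem and the scaling of $h_\sigma$, we have $\mathcal M_Pu_0(e,\tau)=F(\tau)$ for $0<\tau\le\tau_0$, where

$$
F(\tau)=\int_0^1\!\!\int_Gf(g,-\sigma)\,\sigma^{(\ell-Q)/2}\,K_P\big(\delta_{1/\sqrt\sigma}(g^{-1}),\ \tau/\sigma\big)\,dg\,d\sigma. \tag{10}
$$

We show that (10) defines a function satisfying the hypotheses of Lemma 3.

Proposition 2 and Cauchy's estimates on discs of radius $\varepsilon/2$ give

$$
|\partial_\tau^kK_P(g,\tau)|\le C_P\,k!\,(2/\varepsilon)^k\,e^{5|\tau|-c\rho(g)^2}\qquad(\operatorname{Re}\tau\ge0).
$$

Let $\tau\in\overline V$, so that $5|\tau|\le c/2$. By (9), and since $\rho(g^{-1})=\rho(g)$, the $k$-th $\tau$-derivative of the integrand in (10) is at most

$$
C_P\,|f(g,-\sigma)|\;k!\,(2/\varepsilon)^k\,\sigma^{-k-Q/2}\,e^{-c/(2\sigma)} .
$$

Now $\sigma^{-k}e^{-c/(4\sigma)}\le k!\,(4/c)^k$, and $\sigma^{-Q/2}e^{-c/(4\sigma)}$ is bounded. Hence $F$ is holomorphic in $V$, its derivatives are continuous on $\overline V$, and

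$$
\sup_V|F^{(k)}|\le C_{P,u}\Big(\frac8{c\varepsilon}\Big)^k(k!)^2 .
$$

Since $u_0$ is flat at $e$, we have $F(\tau)=O(\tau^k)$ as $\tau\downarrow0$, for every $k$. So all derivatives of $F$ vanish at $0$, and Lemma 3 gives $F\equiv0$.

The equation $F(\tau_0)=0$ reads

$$
\int_{|y|^2<\tau_0}u_0(y,0)\,(\tau_0-|y|^2)\,P(y)\,dy=0 .
$$

The number $\tau_0$ does not depend on $P$, so this holds for all polynomials. By the Weierstrass approximation theorem, $u_0(y,0)=0$ for $|y|^2<\tau_0$.

Finally, let $Y$ be any product of *right*-invariant vector fields. It commutes with $\mathcal L$, so $Yu$ satisfies the same hypotheses as $u$. Thus $Yu_0(y,0)=0$ for $|y|^2<\tau_0$. The right-invariant fields span the tangent space at every point, so $u_0$ is flat at these points. ∎

*Proof of Theorem A.* Let $Z\subset\Omega$ be the set of points where $u(\cdot,0)$ is flat. It is relatively closed and nonempty.

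Let $g\in Z$. For small $r>0$, Proposition 4 applies to $(g',s)\mapsto u(g\,\delta_rg',\,r^2s)$. It shows that $g\cdot(y,0)\in Z$ for all sufficiently small $y$.

An integral curve of $X_j$ has the form $\gamma(a)=g\cdot(ae_j,0)$, and it satisfies $\gamma(a+a')=\gamma(a)\cdot(a'e_j,0)$. On any interval on which $\gamma$ stays in $\Omega$, the set $\gamma^{-1}(Z)$ is therefore both open and closed. So an arc of such a curve in $\Omega$ that meets $Z$ lies in $Z$.

By the Chow–Rashevskii theorem [19, Chapter 2], any two points of the connected manifold $\Omega$ are joined by finitely many such arcs. Hence $Z=\Omega$. ∎

## 5. Proof of Corollary C

We use the following facts about real harmonic functions on any Carnot group [12, Sections 3 and 4].

* $\mathcal H(r)>0$ unless $u_g\equiv0$ on $\{d<r\}$.
* $N_g(u,r)=N_e(u_g\circ\delta_r,1)$.
* A nonzero harmonic function that is homogeneous of degree $k$ has frequency $k$ at $e$.
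* The height and the frequency are related by

$$
\frac d{dr}\log\frac{\mathcal H(r)}{r^{Q-1}}=\frac{2N_g(u,r)}r. \tag{11}
$$

**Part 1.** By Theorem A, the order $k$ of $u$ at $g$ is finite. By Taylor's theorem, $r^{-k}u_g\circ\delta_r$ converges in $C^\infty_{\rm loc}(G)$ to a nonzero polynomial $q$, homogeneous of degree $k$. This polynomial is harmonic, so its height at radius $1$ is positive. Hence

$$
N_g(u,r)=N_e(r^{-k}u_g\circ\delta_r,1)\longrightarrow N_e(q,1)=k.
$$

**Part 2.** Since $u$ is nowhere flat, each zero of $u$ lies in one of the smooth hypersurfaces $\{\partial^\alpha u=0,\ \nabla\partial^\alpha u\ne0\}$.

**Part 3.** Suppose this fails for some $M$. Then there are harmonic functions $u_j$ with $\sup_{B_1}|u_j|=1$ and $\sup_{B_2}|u_j|\le M$, whose orders at some points $g_j\in\overline{B_1}$ tend to infinity. By the interior estimates of [15], a subsequence converges in $C^\infty_{\rm loc}(B_2)$ to a harmonic function $u$, and we may assume $g_j\to g$. Then $\sup_{B_1}|u|=1$ and $u$ is flat at $g$. This contradicts Theorem A.

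**Part 4.** Let $f$ be flat at $g_0$, and let $\Omega'\Subset\Omega$ be a connected open set containing $g_0$. For small $a>0$ the series

$$
v(g,y)=\sum_{k\ge0}\frac{y^{2k}}{(2k)!}(-\mathcal L)^kf(g)
$$

converges uniformly on $\Omega'\times(-a,a)$. It solves $(\mathcal L+\partial_y^2)v=0$ in distributions, so it is smooth. At $y=0$ its odd $y$-derivatives vanish, and its even ones are the functions $(-\mathcal L)^kf$. Thus $v$ is flat at $(g_0,0)$.

Theorem A on the step-two group $G\times\mathbb R$ gives $v\equiv0$, so $f=0$ in $\Omega'$. The sets $\Omega'$ exhaust $\Omega$. ∎

## 6. Proof of Theorem B

**Exponential solutions.** For $w\in\mathbb R$ let

$$
U_w(x,y,z,t)=\exp\Big(-w^2\big(\tfrac14x^4-it\big)+\sqrt3\,w\,(xy+iz)\Big).
$$

With $q=\sqrt3\,wy-w^2x^3$ we have

$$
\partial_x^2U_w=(q^2-3w^2x^2)U_w,\qquad
\partial_y^2U_w=3w^2x^2U_w,\qquad
(x^3\partial_t-y\partial_z)^2U_w=-q^2U_w .
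$$

So $U_w$ solves (1).

Apply Young's inequality $\alpha\beta\le\frac14\alpha^4+\frac34\beta^{4/3}$ with $\alpha=|w|^{1/2}|x|$ and $\beta=\sqrt3\,|w|^{1/2}|y|$. It gives

$$
|U_w|=e^{-\frac14w^2x^4+\sqrt3\,wxy}\le\exp\big(2|w|^{2/3}|y|^{4/3}\big). \tag{12}
$$

**Superposition.** Using the principal branch, put

$$
a(w)=\exp\big(-(1-iw)^{3/4}\big).
$$

If $\operatorname{Im}w\ge0$, then $\operatorname{Re}(1-iw)\ge1$ and $|1-iw|\ge|w|$. So $a$ is holomorphic near the closed upper half-plane, and there

$$
|a(w)|\le\exp\big(-\cos(3\pi/8)\,|w|^{3/4}\big). \tag{13}
$$

Define

$$
u=\operatorname{Re}\int_{\mathbb R}U_w\,a(w)\,dw .
$$

Every derivative of $U_w$ in $(x,y,z,t)$ is $U_w$ times a polynomial in $(w,x,y)$. Since $2/3<3/4$, the bounds (12) and (13) show that all the differentiated integrals converge locally uniformly. Thus $u\in C^\infty(\mathbb R^4)$, and $u$ solves (1).

**Flatness.** At a point with $x=t=0$, every derivative of $u$ is the real part of an integral

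$$
\int_{\mathbb R}p(w)\,e^{i\sqrt3\,wz}\,a(w)\,dw,
$$

where $p$ is a polynomial. If $z\ge0$, the exponential is bounded in the upper half-plane. By (13) and Cauchy's theorem on large half-discs, the integral is zero.

**Nontriviality.** Since $a(-w)=\overline{a(w)}$ for real $w$, the integral $\int e^{i\sqrt3wz}a(w)\,dw$ is real, and so it equals $u(0,0,z,0)$. By injectivity of the Fourier transform, $u\not\equiv0$.

The function $\int e^{-w^2\zeta+w\omega}a(w)\,dw$ is holomorphic for $\operatorname{Re}\zeta>0$ and $\omega\in\mathbb C$. Hence $u$ is real analytic in each of the half-spaces $\pm x>0$. Moreover $u(-x,-y,z,t)=u(x,y,z,t)$. If $u$ vanished on a nonempty open set, it would therefore vanish on both half-spaces, and so everywhere. This proves the first assertion of the theorem.

**Carnot groups.** Fix $r\ge4$. On $G_r=\mathbb R^{r+3}$, with coordinates $(x,y,z,t_0,\dots,t_{r-1})$, define

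$$
(x,y,z,(t_k))\cdot(x',y',z',(t'_k))
=\Big(x+x',\ y+y',\ z+z'-yt_0',\ \Big(t_k+\sum_{j=0}^k\binom kjx^{k-j}t_j'\Big)_k\Big).
$$

This is a semidirect product $\mathbb R^{r+1}\rtimes\mathbb R^2$. The dilations that give $x,y,z,t_k$ the weights $1,1,2,k+1$ are automorphisms. The left-invariant fields of weight one are spanned by

$$
X_1=\partial_x,\qquad X_2=\partial_y,\qquad X_3=\sum_{k=0}^{r-1}x^k\partial_{t_k}-y\,\partial_z .
$$

We have $[X_2,X_3]=-\partial_z$, and $(\operatorname{ad}X_1)^kX_3$ equals $k!\,\partial_{t_k}$ at the origin for $0\le k\le r-1$. So these three fields generate the Lie algebra, and $G_r$ is a Carnot group of step $r$.

On functions of $(x,y,z,t_3)$ alone, $X_1^2+X_2^2+X_3^2$ is the operator in (1). Hence $u(x,y,z,t_3)$ is harmonic on $G_r$, is flat at $e$, and vanishes on no nonempty open set.

Now take any sub-Laplacian on a free Carnot group with at least three generators and step at least four. Its vector fields are free generators. So there is a surjective homomorphism onto $G_4$ that sends them to $X_1,X_2,X_3,0,\dots,0$. This map is open, so the pull-back of our function has the same three properties.

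In each case $\mathcal H(R)>0$ for all $R>0$, so the frequency at $e$ is defined. If it were bounded by $N_0$ near $0$, then (11) would give $\mathcal H(R)\ge c'R^{Q-1+2N_0}$ for small $R$, with $c'>0$. This contradicts flatness. ∎

**Remark.** These functions are flat along a submanifold of codimension two, and this codimension is optimal. Suppose a harmonic function is flat along a piece of smooth hypersurface. Replacing it locally by zero on one side gives another smooth harmonic function. Bony's theorem [7] then forces it to vanish.

## 7. Proof of Theorem D

On $\mathbb H^1\times\mathbb R$ we use coordinates $(x_1,x_2,y,t)$, with

$$
\mathcal L=\big(\partial_{x_1}-\tfrac12x_2\partial_t\big)^2+\big(\partial_{x_2}+\tfrac12x_1\partial_t\big)^2+\partial_y^2 .
$$

Let $\zeta=\frac14(x_1^2+x_2^2)-it$. A direct computation shows that $e^{-w^2\zeta+wy}$ is harmonic for every $w\in\mathbb R$.

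For a large integer $k$ put $b=3\log k$, and define

$$
\gamma_k(s)=e^{-(s-b)^2-ibs},\qquad\psi_k(s)=\tanh^k(s/4)\,\gamma_k(s).
$$

With $\widehat\psi(w)=\int e^{-iws}\psi(s)\,ds$, set

$$
u_k=\frac1{2\pi}\int_{\mathbb R}\widehat{\psi_k}(w)\,e^{-w^2\zeta+wy}\,dw.
$$

*Upper bound.* In the strip $|\operatorname{Im}s|\le3$ we have $|\tanh(s/4)|\le1$, because $3/4<\pi/4$. Hence $|\psi_k(s)|\le e^9k^9e^{-(\operatorname{Re}s-b)^2}$ there. Shifting the contour gives

$$
|\widehat{\psi_k}(w)|\le Ck^9e^{-3|w|}.
$$

So $u_k$ is smooth and harmonic for $|y|<3$, and $\sup_{B_2}|u_k|\le Ck^9$.

*Order of vanishing.* The part of homogeneous degree $j$ in the Taylor series of $e^{-w^2\zeta+wy}$ is $w^j$ times a fixed polynomial. For $j<k$,

$$
\int w^j\widehat{\psi_k}(w)\,dw=2\pi(-i)^j\psi_k^{(j)}(0)=0 .
$$

So $u_k$ has order at least $k$ at $e$.

*Lower bound.* At the point $g_*=(0,0,0,-\frac12)\in B_1$ we have $\zeta=i/2$. By the Fresnel integral,

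$$
|u_k(g_*)|=(2\pi)^{-1/2}\Big|\int_{\mathbb R}\psi_k(s)\,e^{is^2/2}\,ds\Big|
=(2\pi)^{-1/2}\Big|\int_{\mathbb R}\tanh^k\Big(\frac{b+s}4\Big)\,e^{-(1-i/2)s^2}\,ds\Big| .
$$

Since $ke^{-b/2}=k^{-1/2}\to0$, the factor $\tanh^k((b+s)/4)$ tends to $1$ for each $s$. By dominated convergence, $|u_k(g_*)|$ tends to a positive limit.

Thus, for large $k$, the function $u_k$ has order at least $k$ at $e$ and satisfies

$$
\sup_{B_2}|u_k|\le Ck^9\sup_{B_1}|u_k|.
$$

The same holds, with $2C$ in place of $C$, for its real part or its imaginary part. Given a large $M$, take $k=\lfloor(M/2C)^{1/9}\rfloor$. ∎
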